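\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Wandering solutions and boundary effects]{Wandering solutions of the 3D Euler equations in a finite periodic channel, tangent vortex lines and generic loss of smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nadirashvili showed in 1991 that the 2D Euler equations in an annulus have wandering solutions. We prove that the 3D Euler equations in the periodic channel $\T^2\times(0,1)$ also do, which solves a problem posed by Khesin, Misio{\l}ek and Shnirelman. Such solutions exist arbitrarily close to every shear flow and every Beltrami flow. We also give an open condition on the initial vortex lines under which the $H^4$ norm of the solution tends to infinity, in finite or infinite time. In the half-space and in the infinite channel this condition is dense as well. Both results follow from exact monotonicity formulas at points where a vortex line touches a flat wall.
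\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns recurrence and growth for the incompressible Euler equations
\begin{align}\label{eq:E}
\begin{split}
\p_t u+u\cdot\nabla u+\nabla p&=0,\\
\dv u&=0,\\
u\cdot n|_{\p\Omega}&=0,
\end{split}
\end{align}
in a three-dimensional domain with flat walls. Thus $\Omega$ is the periodic channel $\T^2\times(0,1)$ with $\T=\R/\mathbb{Z}$, the infinite channel $\R^2\times(0,1)$, or the half-space $\R^2\times(0,\infty)$. The coordinates are $(x,y,z)$, the inner unit normal is $n$, and $\omega=\curl u$. Our phase spaces are
\begin{align*}
X^s=\{u\in H^s(\Omega):\ \dv u=0,\ u\cdot n|_{\p\Omega}=0\},\qquad s\in\{4,5,\dots,\infty\},
\end{align*}
where $H^\infty=\bigcap_k H^k$ carries its Fr\'echet topology. We write $S_tu_0$ for the solution with datum $u_0$ and $T_*(u_0)\in(0,\infty]$ for its lifespan.

\begin{defi}
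A datum $u_0\in X^s$ is \emph{wandering} if there are a neighborhood $\mathcal U$ of $u_0$ and a time $t_0>0$ such that every $v\in\mathcal U$ satisfies $T_*(v)>t_0$ and
\begin{align*}
S_tv\notin\mathcal U\qquad\text{for all } t_0\le t<T_*(v).
\end{align*}
\end{defi}

Wandering data form an open set. By Poincar\'e's theorem, a finite-dimensional Hamiltonian system with compact phase space has none. Planar ideal fluids behave differently.

\begin{thm}[Nadirashvili \cite{Nad}; see also {\cite[Theorem 3.8]{DEJ}}]
For the 2D Euler equations in $\T\times[0,1]$ there are a non-empty set $\mathcal U$ of vorticities, open in $L^\infty$, and a time $t_0$ such that $S_t(\mathcal U)\cap\mathcal U=\emptyset$ for all $t\ge t_0$.
\end{thm}

\subsection{Motivation}

Nadirashvili's proof uses the conservation of vorticity to keep the solution near a stable flow. This is not available in three dimensions, and planar flows have empty interior in $X^s$. Khesin, Misio{\l}ek and Shnirelman ask for a proof that the 3D Euler equation has wandering solutions \cite[Problem 30]{KMS}, and the question is again listed as open in \cite{Kh}. The closest known results are the non-mixing and non-transitivity theorems of Khesin, Kuksin and Peralta-Salas \cite{KKP1,KKP2}, Cardona and Torres de Lizaur \cite{CT}, and Khesin \cite{Kh}. They use conserved quantities to keep two different open sets apart. A conserved quantity cannot prevent a set from returning to itself.

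A related conjecture of Yudovich \cite{Yud,MSY} states that vorticity gradients grow without bound for a substantial set of flows. In two dimensions, Alazard and Said \cite{AS} proved unboundedness for a dense $G_\delta$ set of data. In three dimensions, growth is known in classes of symmetric flows \cite{Yud,Do,CJ}, and smooth solutions that blow up in finite time have been constructed; see \cite{CH,Zh,ABC} and the references there. To our knowledge, no open subset of $X^s$ was known to consist of data with unbounded solutions.

Our starting point is the boundary effect studied by Zillinger \cite{Zi} in linear inviscid damping. He differentiates the vorticity equation in the normal direction and restricts it to the wall. Impermeability leaves an ordinary differential equation whose forcing is determined, to leading order, by the conserved Dirichlet data of the vorticity. A uniform Sobolev bound makes this forcing non-integrable in time, and the trace theorem then contradicts the bound. For nonlinear planar flows, Lyapunov functions along wall trajectories go back to Yudovich, and to Morgulis, Shnirelman and Yudovich \cite{Yud,MSY}.

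Two things are missing in three dimensions: the vorticity is not a transported scalar, and its boundary values are not conserved. We replace both by the tangencies of vortex lines with the wall, which are transported.

\subsection{Results on wandering solutions}

The first main result answers \cite[Problem 30]{KMS} in the three-dimensional analogue of Nadirashvili's domain.

\begin{thm}[Wandering]\label{thm:wander}
Let $\Omega=\T^2\times(0,1)$. There are a non-empty, open, invariant set $\mathcal C\subset X^\infty$ and a continuous function $\mathcal M:\mathcal C\to\R$ with the following properties.
\begin{itemize}
\item $\mathcal M$ is strictly increasing along every solution in $\mathcal C$.
\item Every point of $\mathcal C$ is wandering, and $t_0$ can be taken arbitrarily small.
\item The closure of $\mathcal C$ contains every $u\in X^\infty$ such that
\begin{align}\label{eq:deg}
\omega_3=\omega\cdot\nabla\omega_3=0\quad\text{at some point of }\{z=0\}.
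\end{align}
\end{itemize}
\end{thm}

Condition \eqref{eq:deg} holds whenever the vorticity is tangent to the lower wall. This covers all shear flows $(U(z),V(z),0)$, all Beltrami flows, and all data that vanish on that wall. The function $\mathcal M$ is explicit; see \eqref{eq:M}.

\subsection{Results on loss of smoothness}

The function $\mathcal M$ might converge, so it does not force growth. For that we use vortex lines that touch the boundary twice.

\begin{defi}\label{def:bit}
A \emph{bitangent} of a divergence-free field $\omega\in C^1(\overline\Omega)$ is a solution $\gamma:[0,\ell]\to\overline\Omega$ of $\gamma'=\omega(\gamma)$ with $\gamma((0,\ell))\subset\Omega$ and $\gamma(0),\gamma(\ell)\in\p\Omega$, such that for $i=0,1$
\begin{align*}
w_i:=\gamma'(i\ell)\ \text{ is orthogonal to } n_i,\qquad k_i:=n_i\cdot\gamma''(i\ell)>0 .
\end{align*}
Here $n_i$ is the inner normal at $\gamma(i\ell)$. Note that $k_i>0$ implies $w_i\neq0$. Let $f_i=n_i\times w_i/|w_i|$, and let $R$ be the value at $\ell$ of the solution of $R'=\nabla\omega(\gamma)R$, $R(0)=\mathrm{Id}$. Set
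\begin{align*}
N=\begin{pmatrix}a&b\\c&d\end{pmatrix}
:=\begin{pmatrix}f_1\cdot Rf_0&f_1\cdot Rn_0\\ n_1\cdot Rf_0&n_1\cdot Rn_0\end{pmatrix},
\qquad I:=\frac{|c|}{|w_0|k_0k_1}.
\end{align*}
The bitangent is \emph{twisted} if $ac<0<cd$. We denote by $\mathcal G^s$ the set of $u\in X^s$ whose vorticity has a twisted bitangent.
\end{defi}

\begin{thm}[Escape to infinity]\label{thm:escape}
Let $\Omega$ be any of the three domains. Suppose that the vorticity of $u_0\in X^s$ has a twisted bitangent with parameters $\ell$ and $I$. Then
\begin{align}\label{eq:main}
\int_0^{T_*}\exp\big(-3\ell\,\|\nabla\omega(t)\|_{L^\infty}\big)\,dt\le\frac{\pi}{2}\Big(\frac{I}{\ell^2}\Big)^{1/3}.
\end{align}
As a consequence,
\begin{align*}
\lim_{t\to T_*}\|u(t)\|_{H^4}=\infty,
\end{align*}
and if $T_*=\infty$, then $\limsup_{t\to\infty}\|\nabla\omega(t)\|_{L^\infty}/\log t\ge 1/(3\ell)$.
\end{thm}

No smallness, symmetry or closeness to a steady flow is assumed.

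\begin{thm}[Size of $\mathcal G^s$]\label{thm:size}
Let $s\in\{4,5,\dots,\infty\}$.
\begin{enumerate}
\item[(i)] In each of the three domains, $\mathcal G^s$ is open and forward invariant, and wandering data are dense in it.
\item[(ii)] In the half-space and the infinite channel, $\mathcal G^s$ is dense in $X^s$.
\item[(iii)] In the periodic channel, the closure of $\mathcal G^s$ contains every smooth shear flow $(0,V(z),0)$.
\end{enumerate}
\end{thm}

\begin{cor}[Generic loss of smoothness]\label{cor:generic}
In the half-space and the infinite channel, there is an open and dense subset of $X^s$ whose elements are wandering and whose solutions satisfy $\|u(t)\|_{H^4}\to\infty$ at both ends of the maximal interval of existence.
\end{cor}

Baire category arguments such as that of \cite{AS} give a residual set and an infinite supremum. Here the set is open, and the norm has an infinite limit.

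\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{sec:prelim} recalls the local theory and explains the mechanism in a model.
\item Section \ref{sec:cusp} constructs $\mathcal M$ and proves Theorem \ref{thm:wander}.
\item Section \ref{sec:bit} proves Theorems \ref{thm:escape} and \ref{thm:size} and Corollary \ref{cor:generic}. It does not depend on Section \ref{sec:cusp}.
\item Section \ref{sec:impl} discusses consequences and what remains open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Euler equations in Lagrangian formulation}

We write $(\nabla v)_{ij}=\p_jv_i$, measure matrices in the operator norm, and set $D_t=\p_t+u\cdot\nabla$. The index $h$ marks horizontal components and derivatives, and $\nabla_h^\perp=(-\p_2,\p_1)$. We use the classical local theory in the following form. See \cite{EM,Te,KL}; the energy method of the last two references applies equally to our unbounded flat domains.

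\begin{prop}\label{prop:local}
For $u_0\in X^s$ there is a unique maximal solution $u\in C([0,T_*);X^s)\cap C^1([0,T_*);H^{s-1})$ of \eqref{eq:E}, and $T_*$ does not depend on $s$. There is $c_0>0$ such that if $\|u(t_1)\|_{H^4}\le K$, then $T_*>t_1+c_0/K$ and $\|u\|_{H^4}\le 2K$ on $[t_1,t_1+c_0/K]$.
\end{prop}

Since $H^4\subset C^2$, the particle flow $\Phi_t$ is a volume-preserving $C^2$ diffeomorphism of $\overline\Omega$ that maps each wall to itself. The vorticity equation $D_t\omega=(\nabla u)\omega$ gives Cauchy's formula
\begin{align}\label{eq:cauchy}
\omega(t,\Phi_t(\cdot))=\nabla\Phi_t\ \omega(0,\cdot).
\end{align}
The flatness of the walls enters through the following observation.

\begin{lem}\label{lem:wall}
At a point of $\p\Omega$ let $B=\nabla u$ and $\nu=n\cdot Bn$. Then
\begin{align*}
B^Tn=\nu n,\qquad Bn=\nu n+\omega\times n .
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:wall}]
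The vector $n$ is constant and $u\cdot n$ vanishes on the wall, so $B^Tn=\nabla(u\cdot n)$ is normal. The second identity follows from $(B-B^T)n=\omega\times n$.
\end{proof}

To construct data we use the operator $\mathcal Av=\int_0^z(v_2,-v_1,0)\,dz'$. For divergence-free $v$,
\begin{align}\label{eq:A}
\curl\mathcal Av=v-(0,0,v_3|_{z=0}),\qquad \mathcal Av|_{z=0}=0.
\end{align}

\subsection{A constant coefficient model for the mechanism}

This subsection is motivation only. For a planar flow above the wall $\{x_2=0\}$, the scalar vorticity satisfies Yudovich's identity
\begin{align*}
D_t(\p_1\omega\,\p_2\omega)=\omega\,(\p_1\omega)^2
\end{align*}
on the wall. Fluid with non-zero vorticity spins, but the wall cannot turn with it, so shear accumulates with a fixed sign.

By Lemma \ref{lem:wall}, the same happens around a vortex line where it is tangent to a wall. Suppose that at both ends of a bitangent $\nabla u$ is the gradient of $(0,-z,0)$. Then
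\begin{align*}
N(t)=\begin{pmatrix}1&-t\\0&1\end{pmatrix}N(0)\begin{pmatrix}1&t\\0&1\end{pmatrix}
=\begin{pmatrix}a-tc&b+t(a-d)-t^2c\\c&d+tc\end{pmatrix}.
\end{align*}
On the other hand $|N(t)|\le\exp(\ell\|\nabla\omega(t)\|_{L^\infty})$, so $c\ne0$ forces growth.

A true solution also carries an unknown strain, which might drive $c$ or the wall vorticity to zero. We remove the strain by normalizing with $|w_i|$ and $k_i$. The twist condition then excludes both degenerations as long as $\nabla\omega$ stays bounded.

\section{Boundary effects and wandering solutions}\label{sec:cusp}

In this section $\Omega=\T^2\times(0,1)$, $\Gamma=\{z=0\}$, and all data are smooth. Let
\begin{align*}
L=\omega\cdot\nabla,\qquad z_j=L^jz,
\end{align*}
so that $z_0=z$ and $z_1=\omega_3$. A \emph{cusp} is a point of $\Gamma$ at which $z_1=z_2=0$. It is \emph{non-degenerate} if $z_3\ne0$ and $\nabla_h\omega_3\ne0$ there. Let $\mathcal C$ be the set of $u\in X^\infty$ that have at least one cusp and only non-degenerate cusps.

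At a non-degenerate cusp, $\omega=(\omega_h,0)$ is non-zero and $\omega_h$ is orthogonal to $\nabla_h\omega_3$. Hence
\begin{align*}
m:=\omega_1\p_2\omega_3-\omega_2\p_1\omega_3\qquad\text{satisfies}\qquad |m|=|\omega|\,|\nabla_h\omega_3|>0 .
\end{align*}
The map $(z_1,z_2):\Gamma\to\R^2$ has invertible differential at such a point. Indeed, its derivative along $\omega$ is $(0,z_3)$, and its derivative along $\nabla_h\omega_3$ has non-zero first component. As $\Gamma$ is compact, $\mathcal C$ is open in the $H^6$ norm, and on $\mathcal C$ the cusps are finite in number and vary continuously. Therefore
\begin{align}\label{eq:M}
\mathcal M(u):=\sum_{\text{cusps}}\operatorname{sign}(m)\Big(\p_3\omega_3-\frac{z_4}{4z_3}\Big)
\end{align}
is continuous on $\mathcal C$ in the $H^6$ norm.

\subsection{A Lyapunov function on the wall}

\begin{lem}\label{lem:cusp}
The map $\Phi_t$ is a bijection from the cusps of $u(0)$ to those of $u(t)$, and it preserves non-degeneracy. Along the trajectory of a non-degenerate cusp,
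\begin{align}\label{eq:cusp}
D_t\Big(\p_3\omega_3-\frac{z_4}{4z_3}\Big)=m,\qquad \big|D_t\log|m|\big|\le3\|\nabla u\|_{L^\infty}.
\end{align}
\end{lem}

\begin{lem}\label{lem:cuspdense}
Every $u\in X^\infty$ satisfying \eqref{eq:deg} lies in the closure of $\mathcal C$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:wander}]
By Lemma \ref{lem:cusp}, $\mathcal C$ is invariant and $\frac{d}{dt}\mathcal M=\sum|m|>0$. Lemma \ref{lem:cuspdense} gives the last property and shows that $\mathcal C$ is non-empty.

Let $u_0\in\mathcal C$. Choose an $H^6$ ball $\mathcal U_0\subset\mathcal C$ around $u_0$ on which $\sum|m|\ge\mu>0$. By Proposition \ref{prop:local} there is $K$ such that, for every sufficiently small $t_0$, all solutions starting in $\mathcal U_0$ exist beyond $t_0$ and satisfy $\|\nabla u\|_{L^\infty}\le K$ on $[0,t_0]$. By \eqref{eq:cusp},
\begin{align*}
\mathcal M(S_tv)\ge\mathcal M(v)+\delta,\qquad\delta:=\mu t_0e^{-3Kt_0},
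\end{align*}
for $v\in\mathcal U_0$ and $t_0\le t<T_*(v)$. Let $\mathcal U\subset\mathcal U_0$ be a neighborhood of $u_0$ on which the oscillation of $\mathcal M$ is less than $\delta$. Then $S_tv\notin\mathcal U$ for all $v\in\mathcal U$ and all such $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cusp}]
The vorticity equation says that $D_t$ and $L$ commute. Write $u_3=\nu z$ with $\nu$ smooth, so that $\nu=\p_3u_3$ on $\Gamma$. Applying $L^j$ to $D_tz=\nu z$ gives
\begin{align}\label{eq:zj}
D_tz_j=\sum_{i=0}^j\binom ji(L^{j-i}\nu)\,z_i .
\end{align}
Along a trajectory in $\Gamma$ we have $z_0=0$, and \eqref{eq:zj} is a triangular linear system. So $z_1=z_2=0$ holds either at all times or at none. Along the trajectory of a cusp,
\begin{align}\label{eq:z34}
D_tz_3=\nu z_3,\qquad D_tz_4=\nu z_4+4(L\nu)z_3 .
\end{align}
Differentiating \eqref{eq:zj} for $j=1$ tangentially, we also find there
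\begin{align*}
D_t\nabla_h\omega_3=\big(\nu-(\nabla_hu_h)^T\big)\nabla_h\omega_3 .
\end{align*}
Thus non-degeneracy is preserved. Together with $D_t\omega=(\nabla u)\omega$, the last equation gives the bound on $D_t\log|m|$.

Next we differentiate $D_t\omega_3=\nu\omega_3+(L\nu)z$ in the normal direction and evaluate at the cusp:
\begin{align*}
D_t\p_3\omega_3=\nu\,\p_3\omega_3+L\nu-\p_3u\cdot\nabla\omega_3 .
\end{align*}
By Lemma \ref{lem:wall}, $\p_3u=(\omega_2,-\omega_1,\nu)$ on $\Gamma$. Hence
\begin{align*}
D_t\p_3\omega_3=L\nu+m .
\end{align*}
By \eqref{eq:z34}, $D_t(z_4/z_3)=4L\nu$. Subtracting a quarter of this identity proves \eqref{eq:cusp}.
\end{proof}

\subsection{Perturbations of the Dirichlet data}

\begin{proof}[Proof of Lemma \ref{lem:cuspdense}]
Let $Y=\omega_h\cdot\nabla_h$. On $\Gamma$ we have $z_2=Y\omega_3+\omega_3\p_3\omega_3$. So cusps are the points where $\omega_3=Y\omega_3=0$, and at a cusp $z_3=Y^2\omega_3$. Membership in $\mathcal C$ thus depends only on $\omega|_\Gamma$.

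Every smooth change $\sigma:\Gamma\to\R^3$ of this trace with $\int_\Gamma\sigma_3=0$ can be realized. Fix $\theta\in C^\infty([0,1])$ equal to $z^2/2$ near $0$ and to $0$ near $1$, and let $W=(\sigma_2,-\sigma_1)$. The field
\begin{align*}
\big(\nabla_h^\perp\Delta_h^{-1}\sigma_3+\theta'(z)W,\ -\theta(z)\dv_hW\big)
\end{align*}
belongs to $X^\infty$, depends continuously on $\sigma$, and has vorticity $\sigma$ on $\Gamma$. It therefore suffices to make the following three arbitrarily small changes of the trace.

\emph{Step 1.} At the point given by \eqref{eq:deg}, the vectors $\omega_h$ and $\nabla_h\omega_3$ are orthogonal. Perturb them to a pair of non-zero orthogonal vectors, keeping $\omega_3=0$ there. Then perturb the Hessian of $\omega_3$ at that point so that $Y^2\omega_3\ne0$, and restore $\int_\Gamma\omega_3=0$ by a change supported elsewhere. We now have one non-degenerate cusp, and it survives all sufficiently small further changes.

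\emph{Step 2.} Choose $\chi\in C^\infty(\Gamma)$ with mean one and support in $\{\omega_3\ne0\}$. Replace $\omega_3$ by $\omega_3-\varepsilon(1-\chi)$, where $\varepsilon$ is a small regular value of $\omega_3|_\Gamma$, which exists by Sard's theorem. Then $\nabla_h\omega_3\ne0$ on $Z=\{\omega_3=0\}\cap\Gamma$, and $Z$ is a finite union of smooth closed curves.

\emph{Step 3.} Replace $\omega_h$ by $\omega_h-\varepsilon'\nabla_h\omega_3$, where $\varepsilon'$ is a small regular value of $Y\omega_3/|\nabla_h\omega_3|^2$ on $Z$. The cusps are now finitely many simple zeros of $Y\omega_3|_Z$. Adding $\varepsilon''\nabla_h^\perp\omega_3$ to $\omega_h$ does not change $Y\omega_3$, and for small $\varepsilon''\ne0$ it makes $\omega_h$ non-zero at every cusp. There $\omega_h$ is a non-zero tangent vector of $Z$, so $Y^2\omega_3\ne0$.
\end{proof}

\section{Bitangent vortex lines and loss of smoothness}\label{sec:bit}

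\subsection{Monotonicity at the two ends}

Let $\gamma$ be a bitangent. Since $\dv\omega=0$, we have $\det R=1$. Moreover $Rw_0=w_1$. The frames $(w_i/|w_i|,f_i,n_i)$ are orthonormal and positively oriented. In these frames $R$ is block upper triangular, with diagonal blocks $|w_1|/|w_0|$ and $N$. Hence
\begin{align}\label{eq:det}
ad-bc=|w_0|/|w_1| .
\end{align}
If $c\ne0$, define
\begin{align*}
\Lambda_0=|w_0|k_0^2\,\frac dc,\qquad \Lambda_1=-|w_1|k_1^2\,\frac ac .
\end{align*}
The bitangent is twisted exactly when $c\ne0$ and $\Lambda_0,\Lambda_1>0$. In that case we set
\begin{align}\label{eq:Q}
Q:=I\sqrt{\Lambda_0\Lambda_1}=\Big(-ad\,\frac{|w_1|}{|w_0|}\Big)^{1/2}.
\end{align}

\begin{lem}\label{lem:mono}
Let $u$ solve \eqref{eq:E}, and let $\gamma$ be a twisted bitangent of $\omega(0)$. For $0\le t<T_*$, the curve $\gamma_t=\Phi_t\circ\gamma$ is a twisted bitangent of $\omega(t)$ with the same $\ell$, and
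\begin{align}\label{eq:mono}
\frac{d}{dt}I=0,\qquad\frac d{dt}\Lambda_i=|w_i|^2k_i^2\quad(i=0,1).
\end{align}
\end{lem}

The next lemma replaces the conservation of Dirichlet data in \cite{Zi}: an upper bound on $\nabla\omega$ gives a lower bound on the forcing.

\begin{lem}\label{lem:rate}
In the setting of Lemma \ref{lem:mono}, let $M=M(t)=\|\nabla\omega(t)\|_{L^\infty}$. Then
\begin{align}\label{eq:rate}
\frac d{dt}\arctan Q\ \ge\ I^{-1/3}M^{-2/3}e^{-2\ell M}.
\end{align}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:escape}]
Since $(\ell M)^{2/3}\le e^{\ell M}$, the right-hand side of \eqref{eq:rate} is at least $(\ell^2/I)^{1/3}e^{-3\ell M}$. Integrating and using $0<\arctan Q<\pi/2$ gives \eqref{eq:main}. If $T_*=\infty$, then \eqref{eq:main} excludes that $3\ell M(t)\le\log t$ for all large $t$, which gives the logarithmic bound.

Suppose that $\|u(t_j)\|_{H^4}\le K$ along a sequence $t_j\to T_*$. By Proposition \ref{prop:local}, $T_*=\infty$ and $M\le CK$ on each interval $[t_j,t_j+c_0/K]$. The union of these intervals has infinite measure, which contradicts \eqref{eq:main}.
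\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
By \eqref{eq:cauchy}, $\gamma_t'=\omega(t,\gamma_t)$. As $\Phi_t$ preserves $\Omega$ and each wall, $\gamma_t$ lies in $\Omega$ except at its ends, where it is tangent to the boundary. Let $B_i$ be the value of $\nabla u(t)$ at $\gamma_t(i\ell)$, and put
\begin{align*}
\alpha_i=\frac{w_i\cdot B_iw_i}{|w_i|^2},\qquad\beta_i=f_i\cdot B_if_i,\qquad\nu_i=n_i\cdot B_in_i .
\end{align*}
Incompressibility gives $\alpha_i+\beta_i+\nu_i=0$. A dot denotes $\frac{d}{dt}$.

\emph{The quantities $|w_i|$ and $k_i$.} The matrices $F_i=\nabla\Phi_t(\gamma(i\ell))$ satisfy $\dot F_i=B_iF_i$, and $w_i(t)=F_iw_i(0)$. By Lemma \ref{lem:wall}, $n_i\cdot F_in_i=\exp\int_0^t\nu_i$. Let $\zeta_i$ be the distance to the wall containing $\gamma(i\ell)$. Then $(\zeta_i\circ\Phi_t)/\zeta_i$ extends continuously to that wall, with value $n_i\cdot F_in_i$ at $\gamma(i\ell)$. Since
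\begin{align*}
\zeta_i(\gamma_t(\tau))=\tfrac12k_i(t)(\tau-i\ell)^2+o\big((\tau-i\ell)^2\big),
\end{align*}
we obtain $k_i(t)=k_i(0)\exp\int_0^t\nu_i>0$. Thus $\gamma_t$ is a bitangent, and
\begin{align}\label{eq:wk}
\frac d{dt}|w_i|=\alpha_i|w_i|,\qquad\dot k_i=\nu_ik_i .
\end{align}

\emph{The matrix $N$.} Differentiating \eqref{eq:cauchy} in space shows that $\nabla\Phi_t(\gamma)$ maps solutions of the linearized vortex line equation along $\gamma$ to solutions along $\gamma_t$. Hence $R(t)=F_1R(0)F_0^{-1}$, and
\begin{align*}
\dot R=B_1R-RB_0 .
\end{align*}
Let $O_i$ be the matrix with columns $w_i/|w_i|$, $f_i$, $n_i$. Then $O_1^TRO_0$ solves the same equation with $B_i$ replaced by $\tilde B_i=O_i^T(B_iO_i-\dot O_i)$.

The first column of $\tilde B_i$ is $(\alpha_i,0,0)^T$, because $\dot w_i=B_iw_i$. The normal $n_i$ is constant, and $\dot f_i$ is orthogonal to both $f_i$ and $n_i$. Lemma \ref{lem:wall} gives
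\begin{align*}
n_i\cdot B_if_i=0,\qquad f_i\cdot B_in_i=f_i\cdot(w_i\times n_i)=-|w_i| .
\end{align*}
All the matrices involved are block upper triangular, so their lower right blocks satisfy
\begin{align*}
\dot N=\begin{pmatrix}\beta_1&-|w_1|\\0&\nu_1\end{pmatrix}N-N\begin{pmatrix}\beta_0&-|w_0|\\0&\nu_0\end{pmatrix}.
\end{align*}
In particular,
\begin{align}\label{eq:acd}
\begin{split}
\dot a&=(\beta_1-\beta_0)a-|w_1|c,\\
\dot c&=(\nu_1-\beta_0)c,\\
\dot d&=(\nu_1-\nu_0)d+|w_0|c .
\end{split}
\end{align}

\emph{Removing the strain.} By \eqref{eq:acd}, $c$ never vanishes. Since $\nu_1-\beta_0=\alpha_0+\nu_0+\nu_1$, \eqref{eq:wk} shows that $I$ is constant. Furthermore,
\begin{align*}
\frac d{dt}\Big(\frac dc\Big)=(\beta_0-\nu_0)\frac dc+|w_0|,\qquad
\frac d{dt}\Big(\frac ac\Big)=(\beta_1-\nu_1)\frac ac-|w_1|,
\end{align*}
while $\frac d{dt}\log(|w_i|k_i^2)=\alpha_i+2\nu_i=\nu_i-\beta_i$. This proves \eqref{eq:mono}. Both $\Lambda_i$ increase, so $\gamma_t$ stays twisted.
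\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rate}]
By \eqref{eq:mono} and the inequality between arithmetic and geometric means,
\begin{align*}
\dot Q=I\,\frac{|w_0|^2k_0^2\Lambda_1+|w_1|^2k_1^2\Lambda_0}{2\sqrt{\Lambda_0\Lambda_1}}\ \ge\ I|w_0||w_1|k_0k_1=|c||w_1| .
\end{align*}
By \eqref{eq:det} and \eqref{eq:Q},
\begin{align}\label{eq:bc}
-bc\,\frac{|w_1|}{|w_0|}=1+Q^2 .
\end{align}
Hence $b\ne0$ and
\begin{align}\label{eq:arctan}
\frac d{dt}\arctan Q\ge\frac{|w_0|}{|b|}.
\end{align}

It remains to bound $|w_0|$ from below. Gronwall's inequality gives $|R|\le e^{\ell M}$, so $|b|\le e^{\ell M}$ and $|w_1|\le e^{\ell M}|w_0|$. Also $0<k_i=n_i\cdot(\nabla\omega)w_i\le M|w_i|$. Inserting $|c|=I|w_0|k_0k_1$ into \eqref{eq:bc}, we get
\begin{align*}
1\le I\,|b|\,|w_1|\,k_0k_1\le I\,M^2e^{3\ell M}|w_0|^3 .
\end{align*}
Thus $|w_0|\ge I^{-1/3}M^{-2/3}e^{-\ell M}$, and \eqref{eq:rate} follows from \eqref{eq:arctan}.
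\end{proof}

\subsection{Stability under perturbations}

\begin{lem}\label{lem:open}
Let $\gamma$ be a twisted bitangent of $\omega$, and fix a compact neighborhood of $\gamma$ in $\overline\Omega$. Every divergence-free field sufficiently close to $\omega$ in $C^1$ on this neighborhood has a twisted bitangent. Its parameters $\ell,w_i,k_i,N$ converge to those of $\gamma$ as the field converges to $\omega$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:open}]
Extend all fields across the walls by a fixed bounded $C^1$ extension operator. Let $\varphi_\tau$ be the flow of $\omega$, and let $\zeta_1$ be the signed distance to the wall containing $\gamma(\ell)$. For $q\in\p\Omega$ near $\gamma(0)$ and $\tau$ near $\ell$, consider
\begin{align*}
E(q,\tau)=\big(n_0\cdot\omega(q),\ \zeta_1(\varphi_\tau q),\ n_1\cdot\omega(\varphi_\tau q)\big).
\end{align*}
This map is $C^1$, depends continuously in $C^1$ on $\omega\in C^1$, and vanishes at $(\gamma(0),\ell)$. Its derivatives there in the directions $(w_0,0)$, $(f_0,0)$ and $(0,1)$ are
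\begin{align*}
(k_0,0,k_1),\qquad(*,c,*),\qquad(0,0,k_1).
\end{align*}
Their determinant is $k_0ck_1\ne0$, so the zero persists and varies continuously.

The corresponding vortex line is $C^2$ close to $\gamma$. Near each end, its signed distance to the wall is strictly convex with a double zero at the end, and hence positive elsewhere. Away from the ends, it stays close to a compact subset of $\Omega$. It is therefore a bitangent. Its parameters vary continuously, so the strict inequalities $ac<0<cd$ persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size} (i)]
Openness and forward invariance follow from Lemmas \ref{lem:open} and \ref{lem:mono}.

Let $\mathcal U_0\subset\mathcal G^s$ be open and non-empty. After shrinking it, we may assume that $\mathcal U_0$ is bounded in $H^4$ and that, for some constants $\ell_0,I_0$, each of its elements has a twisted bitangent with $\ell<\ell_0$ and $I<I_0$. Call such bitangents admissible. For every $v$ that has one, set
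\begin{align*}
\mathcal L(v)=\sup\{\arctan Q(\gamma):\ \gamma\text{ is an admissible bitangent of }\curl v\}\in(0,\tfrac\pi2].
\end{align*}
By Lemma \ref{lem:open}, $\mathcal L$ is lower semicontinuous. Admissibility is preserved in time, since $\ell$ and $I$ are conserved.

By Proposition \ref{prop:local}, there are $t_0,M_0>0$ such that all solutions starting in $\mathcal U_0$ exist beyond $t_0$ and satisfy $M\le M_0$ on $[0,t_0]$. The right-hand side of \eqref{eq:rate} decreases in $I$, $\ell$ and $M$. Hence
\begin{align*}
\mathcal L(S_tv)\ge\mathcal L(v)+\delta,\qquad\delta:=t_0I_0^{-1/3}M_0^{-2/3}e^{-2\ell_0M_0},
\end{align*}
for $v\in\mathcal U_0$ and $t_0\le t<T_*(v)$. The set
\begin{align*}
\mathcal U=\Big\{v\in\mathcal U_0:\ \mathcal L(v)>\sup_{\mathcal U_0}\mathcal L-\delta\Big\}
\end{align*}
is open and non-empty. For $v\in\mathcal U$ and $t_0\le t<T_*(v)$ we have $\mathcal L(S_tv)>\sup_{\mathcal U_0}\mathcal L$, so $S_tv\notin\mathcal U_0$. All points of $\mathcal U$ are thus wandering.
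\end{proof}

\begin{rem}
The function $\mathcal L$ is invariant under horizontal translations, so $S_tv$ avoids every translate of $\mathcal U_0$. In the unbounded domains, the wandering is therefore not caused by a drift to spatial infinity.
\end{rem}

\subsection{Density in the half-space and the infinite channel}

\begin{lem}\label{lem:example}
There is a smooth divergence-free field $v_*$, compactly supported in $\R^2\times[0,1)$ and tangent to $\{z=0\}$, whose vorticity has a twisted bitangent.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:example}]
Let $g(x)=x^2(\frac\pi2-x)^2$ and $\eta=z-g(x)$. The polynomial field
\begin{align*}
\omega=\big(1,\ -y-2\eta,\ y+\eta+g'(x)\big)
\end{align*}
is divergence-free. The curve $\gamma(\tau)=(\tau,0,g(\tau))$, $0\le\tau\le\frac\pi2$, is a bitangent, and its height is less than $\frac12$. In the coordinates $(x,y,\eta)$, vortex lines satisfy
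\begin{align*}
x'=1,\qquad\begin{pmatrix}y\\\eta\end{pmatrix}'=P\begin{pmatrix}y\\\eta\end{pmatrix},\qquad P=\begin{pmatrix}-1&-2\\1&1\end{pmatrix}.
\end{align*}
At both ends $g=g'=0$, and the frame is the standard one. Since $P^2=-\mathrm{Id}$, we find $N=\exp(\frac\pi2P)=P$. So $\gamma$ is twisted.

It remains to find the velocity. By \eqref{eq:A}, the horizontal polynomial field
\begin{align*}
v=\mathcal A\omega+\Big(0,\int_0^x\omega_3(x',y,0)\,dx',0\Big)
\end{align*}
has curl $\omega$. There is a polynomial $q$ with $\Delta q=\dv v$ and $q=\p_zq=0$ at $z=0$, because the power series in $z$ terminates. Then $v-\nabla q$ is divergence-free and tangent to the wall. Let $\chi\in C_c^\infty(\R^2\times[0,1))$ equal one near $\gamma$, and set
\begin{align*}
v_*=\curl\big(\chi\,\mathcal A(v-\nabla q)\big).
\end{align*}
By \eqref{eq:A}, $v_*$ is tangent to the wall and equals $v-\nabla q$ near $\gamma$.
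\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size} (ii)]
Let $u\in X^s$, $\varepsilon>0$ and $u_j=u+\varepsilon v_*(\cdot-je_1)$. As $u\in H^4$, the translates $\curl u(\cdot+je_1)$ tend to zero in $C^1$ on compact sets when $j\to\infty$. Hence
\begin{align*}
\varepsilon^{-1}\curl u_j(\cdot+je_1)\to\curl v_*
\end{align*}
in the same sense. Having a twisted bitangent is invariant under horizontal translations and under multiplication by positive constants. By Lemma \ref{lem:open}, $u_j\in\mathcal G^s$ for large $j$. Finally, $\|u_j-u\|_{H^k}=\varepsilon\|v_*\|_{H^k}$ for every $k$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
If $u(t)$ solves \eqref{eq:E}, then so does $-u(-t)$. So Theorem \ref{thm:escape} applies backward in time to data in $-\mathcal G^s$. By Theorem \ref{thm:size} (i) and (ii), the sets $\mathcal G^s$ and $-\mathcal G^s$ and the set of wandering data are all open and dense. Their intersection has the stated properties.
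\end{proof}

\subsection{Perturbations of shear flows}

Near a shear flow the vortex lines are almost straight. We let them drift slowly along a planar arch, and use a small periodic ripple to make both ends tangent to the wall.

\begin{proof}[Proof of Theorem \ref{thm:size} (iii)]
The vorticity of $u_*=(0,V(z),0)$ is $\omega_*=(\kappa(z),0,0)$ with $\kappa=-V'$. We extend $\kappa$ smoothly to $\R$. After adding a small multiple of $(0,z,0)$, we may assume $\kappa(0)\ne0$. The set $\mathcal G^s$ is invariant under rotation by $\pi$ about the $z$-axis and under positive multiples, so we may assume $\kappa(0)=1$.

\emph{Step 1: a planar arch.} We claim that there is $H\in C_c^\infty((-\frac12,\frac12)^2)$, with $\kappa(z)>0$ on its support, such that the field
\begin{align*}
Z(y,z)=\kappa(z)^{-1}(-\p_zH,\p_yH)
\end{align*}
has an orbit $(\xi(\sigma),\eta(\sigma))$, $0\le\sigma\le\Sigma$, with
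\begin{align}\label{eq:arch}
\eta(0)=\eta(\Sigma)=0,\qquad\eta'(0)>0>\eta'(\Sigma),\qquad\eta>0\text{ on }(0,\Sigma),
\end{align}
and such that the linearized flow $N_Z$ over $[0,\Sigma]$ satisfies $ac<0<cd$.

The Hamiltonian field $(y^2+z^2)(-z,y)$ has the orbit $(\cos\sigma,\sin\sigma)$, $0\le\sigma\le\pi$. In polar coordinates its flow is $(\rho,\vartheta)\mapsto(\rho,\vartheta+\rho^2\sigma)$, so the linearization at time $\pi$ is $-\left(\begin{smallmatrix}1&0\\2\pi&1\end{smallmatrix}\right)$. Push the field forward by the area-preserving map $(y,z)\mapsto(y-z,z)$. This keeps \eqref{eq:arch} and changes the linearization to
\begin{align*}
\begin{pmatrix}2\pi-1&2\pi\\-2\pi&-2\pi-1\end{pmatrix},
\end{align*}
which has the required signs.

Let $H_1$ be the Hamiltonian of this field, cut off away from the orbit, and put $H(y,z)=r^2H_1(y/r,z/r)$. In the rescaled variables, $Z$ is the field of $H_1$ divided by $\kappa(rz)$. It converges in $C^1$ to the field of $H_1$ as $r\to0$. The transversal crossings in \eqref{eq:arch} and the strict sign conditions persist, so the claim holds for small $r$. We fix such an $r$ and extend $H$ periodically in $y$.

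\emph{Step 2: the ripple.} Put $p_0=\eta'(0)>0$ and $p_1=-\eta'(\Sigma)>0$. Choose $\phi\in C^\infty(\T)$ such that
\begin{align}\label{eq:ripple}
\begin{split}
\phi(x)=-p_0x+x^2,\quad\phi(\tfrac12-x)=-p_1x+x^2\qquad&\text{for }|x|\le x_0,\\
p_0x+\phi(x)>0,\quad p_1x+\phi(\tfrac12-x)>0\qquad&\text{for all }x>0,
\end{split}
\end{align}
for some $x_0>0$. It suffices to multiply the two quadratics by cut-off functions with values in $[0,1]$ and sufficiently small supports around $0$ and $\frac12$.

For a large integer $j$, let $J=j+\frac12$ and $\delta=\Sigma/J$. Define $\omega^\delta$ as the push-forward of the divergence-free field
\begin{align*}
\big(\kappa(z),-\delta\p_zH,\delta\p_yH\big)
\end{align*}
by the volume-preserving map $(x,y,z)\mapsto(x,y,z+\delta\phi(x))$. Then $\omega^\delta$ is divergence-free, and $\omega^\delta\to\omega_*$ in $C^\infty(\overline\Omega)$ as $j\to\infty$. By the divergence theorem, its flux through $\{z=0\}$ equals $\delta\int_{\T^2}\p_yH|_{z=0}=0$.

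By \eqref{eq:A}, the field
\begin{align*}
u_*+\mathcal A(\omega^\delta-\omega_*)+\big(\nabla_h^\perp\Delta_h^{-1}\omega^\delta_3|_{z=0},\,0\big)
\end{align*}
has curl $\omega^\delta$. Its Leray projection $u^\delta\in X^\infty$ has the same curl and converges to $u_*$ in $X^\infty$.

\emph{Step 3: the bitangent.} Up to an increasing reparametrization,
\begin{align*}
x\mapsto\big(x,\ \xi(\delta x),\ g(x)\big),\qquad g(x)=\eta(\delta x)+\delta\phi(x),\qquad0\le x\le J,
\end{align*}
is a vortex line of $\omega^\delta$. By \eqref{eq:ripple}, $g=g'=0$ at both ends.

By \eqref{eq:arch}, there is $c_1>0$ with $\eta(\delta x)\ge c_1\delta\min(x,J-x)$. Fix $K>\max(x_0,\|\phi\|_{L^\infty}/c_1)$. Then $g>0$ on $[K,J-K]$. For small $\delta$ we have $g''=2\delta+O(\delta^2)>0$ on $[0,x_0]$. On $[x_0,K]$, the function $g/\delta$ converges uniformly to $p_0x+\phi(x)>0$. The same arguments apply near $x=J$. Thus, for large $j$, we have $0<g<1$ on $(0,J)$ and $g''>0$ at both ends, and the curve is a bitangent.

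The matrix $N$ represents the map $\R^3/\R w_0\to\R^3/\R w_1$ induced by $R$. Identify both quotients with the $(y,z)$-plane, which is transversal to $w_0$ and $w_1$. The induced map is then the derivative of the map from $\{x=0\}$ to $\{x=J\}$ along the lifted vortex lines. Since $\phi(0)=\phi(J)=0$, this derivative is $N_Z$.

Finally, $n_i=e_3$ and $w_i=(1,*,0)$, so $f_i\equiv|w_i|e_2$ modulo $w_i$. The entries of $N$ and $N_Z$ therefore have the same signs, and $u^\delta\in\mathcal G^s$.
\end{proof}

\section{Implications for the long-time dynamics}\label{sec:impl}

By Theorem \ref{thm:escape}, a global solution whose $H^4$ norm stays bounded along some sequence $t_j\to\infty$ has no twisted bitangent at any time. This applies to steady, traveling, periodic and quasi-periodic flows, and to all recurrent ones. In the half-space and the infinite channel, the data of all such solutions together form a nowhere dense set, by Corollary \ref{cor:generic}. This set does contain non-zero flows, for example Gavrilov's compactly supported steady solutions \cite{Gav}.

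The following questions are not settled here.
\begin{itemize}
\item \emph{Genericity in the periodic channel.} Neither $\mathcal C$ nor $\mathcal G^s$ is dense there. For the steady flow $(0,\cos(2\pi x)\cosh(z-\frac12),0)$, and for all data near it, $n\cdot(\omega\cdot\nabla)\omega<0$ at every wall point where $\omega\cdot n=0$. Such data have no cusps and no bitangents.
\item \emph{Other domains.} On a curved wall, Lemma \ref{lem:wall} acquires a term involving the velocity and the curvature, which has no sign. Our argument does not cover curved walls or manifolds without boundary.
\item \emph{The nature of the growth.} Theorem \ref{thm:escape} does not decide whether $T_*$ is finite. For global solutions it does not show that $\|\omega\|_{L^\infty}$ grows, and we do not claim that the logarithmic rate is sharp.
\end{itemize}

\end{document}
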